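\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\aC}{\mathcal{C}}
\newcommand{\aL}{\mathcal{L}}
\newcommand{\aO}{\mathcal{O}}
\newcommand{\aV}{\mathcal{V}}
\newcommand{\aW}{\mathcal{W}}
\newcommand{\ser}[2]{#1(\!(#2)\!)}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SP}{SP}
\DeclareMathOperator{\id}{id}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{cons}[equation]{Construction}
\newtheorem{notn}[equation]{Notation}

\begin{document}

\title{Division Rings with Prescribed $K$-Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Thomason realized every connective spectrum as the $K$-theory of a
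symmetric monoidal category. This paper considers the categories of
finite-dimensional vector spaces over division rings and shows that
their higher $K$-groups are arbitrary: every sequence of abelian groups
occurs, for a division algebra over any given field. A variant before
group completion identifies the homology of the general linear groups
with that of the symmetric powers of a prescribed connected space.
\end{abstract}

\maketitle

\section{Introduction}

Segal's construction \cite{Segal} assigns a connective spectrum to a
symmetric monoidal category, and Thomason \cite{Thomason} proved that
all connective spectra arise from it. Mandell \cite{Mandell} gave a
second proof, together with a version before group completion. More
recently, Ramzi, Sosnilo, and Winges \cite{RSW} realized every spectrum
as the $K$-theory of a stable $\infty$-category. The categories in these
theorems are built for the purpose, and one would like to know how much
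of this freedom remains in the examples that motivated the subject. The
most restrictive of those examples is the category of finite-dimensional
vector spaces over a division ring $D$. Here $K_0(D)=\bZ$, and dimension
rules out any Eilenberg swindle. When $D$ is commutative, the higher
groups are also strongly constrained. For instance, every finite subgroup
of $K_1(D)$ is cyclic, and $K_1(D)$ and $K_3(D)$ never both vanish.

This paper shows that without commutativity there are no constraints on
the higher $K$-groups. We fix a field $k$, and by a \emph{division
algebra} we mean a division ring containing $k$ in its center, of any
dimension over $k$. We write $K(D)$ for the $K$-theory spectrum of $D$.

Our examples are the Malcev--Neumann series fields
\[
D=\ser{U}{G},
\]
where $G$ is a group with a two-sided invariant total order and $U$ is a
division algebra. In Section~\ref{secgroup}, we construct $G$ with the
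homology of a given space. In Section~\ref{seccoef}, we construct $U$ so
that certain unit groups of orders in the matrix rings $M_m(D)$ are
acyclic. These groups are the stabilizers for the action of $\GL_m(D)$
on a contractible complex of lattices, whose orbit space is the $m$-th
symmetric power of $BG$. In Section~\ref{secpf}, we deduce the main
theorem from this action.

\begin{thm}\label{main}
Let $Y$ be a connected space and $U_0$ a division algebra. There is a
division algebra $D$ containing $U_0$ such that
\[
K(D)\simeq H\bZ\wedge Y_+.
\]
In particular, $K_n(D)\cong H_n(Y;\bZ)$ for all $n$.
\end{thm}

Taking $Y$ to be a wedge of Moore spaces solves the inverse problem for
the $K$-groups of division rings.

\begin{cor}\label{corgroups}
For any abelian groups $A_1,A_2,\dotsc$, there is a division algebra $D$
over $k$ with $K_n(D)\cong A_n$ for all $n\geq1$. If $k$ and all the
$A_n$ are countable, then $D$ can be taken countable.
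\end{cor}

As in \cite{Mandell}, the argument also gives a statement before group
completion. Write $\SP^mY=Y^m/\Sigma_m$ for the $m$-th symmetric power,
so that $\coprod_m\SP^mY$ is the free commutative monoid on $Y$.

\begin{thm}\label{mainuncomp}
The division algebra in Theorem~\ref{main} can be chosen so that there
is a map
\[
\coprod_{m\geq0}B\GL_m(D)\longrightarrow\coprod_{m\geq0}\SP^mY
\]
in the homotopy category of $E_\infty$ spaces that preserves $m$ and
induces an isomorphism on integral homology. For $m=1$, the map
$BD^\times\to Y$ has acyclic homotopy fiber.
\end{thm}

Thus every connected homotopy type is a plus construction on the
classifying space of the multiplicative group of a division ring. When
$Y$ is a point, we find that every division algebra embeds in one for
which all the groups $\GL_m(D)$ are acyclic. When $Y=S^2$, we get a
division algebra with $B\GL_m(D)^+\simeq\mathbb{C}P^m$ for every $m$.

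The proofs use the following strengthening of the Kan--Thurston theorem
\cite{KanThurston}, both to choose $G$ and to construct $U$. Throughout
the paper, orders on groups are two-sided invariant.

\begin{thm}\label{mainKT}
For every connected space $Y$, there is an orderable group $G$ and a map
$BG\to Y$ with acyclic homotopy fiber.
\end{thm}

On the level of spectra there is a constraint, since $K(D)$ is a module
over $K(k)$. Theorem~\ref{main} realizes all the connective generalized
Eilenberg--Mac\,Lane spectra with $\pi_0=\bZ$. We do not determine which
other $K(k)$-modules occur. After localizing at the characteristic,
however, the answer is complete.

\begin{cor}\label{corlocal}
Let $p$ be a prime. A spectrum is equivalent to $K(D)_{(p)}$ for some
division ring $D$ of characteristic $p$ if and only if it is a
connective $p$-local generalized Eilenberg--Mac\,Lane spectrum with
$\pi_0\cong\bZ_{(p)}$.
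\end{cor}

We know of no earlier realization theorem for the higher $K$-groups of
division rings. The closest results in low degrees are those of Cohn
\cite[\S5.5]{CohnSkew}, whose HNN construction yields division rings with
$K_1=0$, and of Ara, Goodearl, and Pardo \cite{AGP}, who realize all
countable abelian groups as $K_0$ of simple von Neumann regular rings.

Several of our tools come from elsewhere. In place of the Eilenberg
swindle we use an algebraic form of Fell's absorption principle
\cite{Fell}, that the regular representation absorbs other
representations under tensor product. We combine it with a conjugacy
principle due to Cohn and Schofield \cite{CohnSkew,Schofield} and with
the K\"unneth argument that Baumslag, Dyer, and Heller \cite{BDH} use for
mitotic groups. Our orderings come from the Magnus ordering of free
groups and from invariant orders on coset spaces; compare
\cite{Bergman,ADS}. The complex of lattices plays the role of the
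Goldman--Iwahori space of norms \cite{GoldmanIwahori}. Its definition
resembles that of Rognes' common basis complex \cite{Rognes}, and the
proof of contractibility uses ideas from tropical convexity \cite{JSY}.

\section{Review of series fields and the $K$-theory functor}
\label{secrev}

This section collects the standard results that we use, starting with
our conventions.

\begin{notn}
Homomorphisms of division algebras are $k$-linear, and an
\emph{extension} of $U$ is a division algebra containing $U$. Homology
has integer coefficients. A space $Z$ is \emph{$n$-acyclic} if
$\tilde H_j(Z)=0$ for $j\leq n$, and \emph{acyclic} if this holds for all
$n$. We apply these terms to groups through their classifying spaces.
\end{notn}

Free groups are orderable, and orderability passes to subgroups and to
directed unions. For an ordered group $G$ and a division algebra $U$, let
$\ser UG$ be the set of formal series $a=\sum a_gg$ with $a_g\in U$ whose
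support $\{g\mid a_g\neq0\}$ is well ordered. In multiplying series, we
let the elements of $G$ commute with those of $U$. The following is due
to Malcev and Neumann; see \cite{Neumann} or \cite[\S2.4]{CohnSkew}.

\begin{thm}\label{thmMN}
Let $G$ be an ordered group.
\begin{enumerate}
\item If $S,T\subset G$ are well ordered, then so is $ST$, and each of
its elements has only finitely many expressions $st$.
\item If $S\subset G_{>1}$ is well ordered, then so is the monoid it
generates, and each element of this monoid is a product of elements of
$S$ in only finitely many ways.
\item $\ser UG$ is a division algebra.
\end{enumerate}
\end{thm}

For nonzero $a\in\ser UG$, let $v(a)$ be the least element of its
support, and put $v(0)=\infty$. Then $v(ab)=v(a)v(b)$. The set
$\aO=\{a\mid v(a)\geq1\}$ is a local ring, and
\[
g\aO=\aO g=\{a\mid v(a)\geq g\}\qquad(g\in G).
\]

An $m\times m$ matrix over a ring is \emph{full} if it is not the product
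of an $m\times r$ matrix and an $r\times m$ matrix with $r<m$. The tensor
ring of a bimodule over a division ring is a free ideal ring, and a free
ideal ring has a universal field of fractions
\cite[\S\S2.4, 2.6, 7.5]{CohnFIR}. We need these results in the following
form.

\begin{thm}[Cohn]\label{thmCohn}
Let $U$ be a division algebra and $M$ a $U$-bimodule on which $k$ acts
centrally. The tensor ring $T=U\oplus M\oplus(M\otimes_UM)\oplus\dotsb$
embeds in a division algebra over which every full matrix over $T$ is
invertible.
\end{thm}

For a permutative category $\aC$, let $K\aC$ be Segal's $\Gamma$-space
\cite[\S2]{Segal}, \cite[\S3]{Mandell}. It is special, and its underlying
space is the nerve of $\aC$. For a simplicial permutative category, we
apply $K$ in each degree and take the diagonal, which is again a special
$\Gamma$-space. The spectrum $K(D)$ is associated to $K\aV_D$, where
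$\aV_D$ is the groupoid of right $D$-vector spaces $D^m$, $m\geq0$, under
block sum. For a simplicial set $Y$, we regard
$\bN[Y]=\coprod_m\SP^mY$ as a simplicial permutative category with only
identity morphisms.

\begin{prop}\label{propK}
\leavevmode
\begin{enumerate}
\item A map of special $\Gamma$-spaces that is a homology isomorphism on
underlying spaces induces an equivalence of spectra.
\item The spectrum associated to $K\bN[Y]$ is $H\bZ\wedge Y_+$.
\item If $Y\to Y'$ is a homology isomorphism, then so is
$\SP^mY\to\SP^mY'$.
\end{enumerate}
\end{prop}

\begin{proof}
In (1), the K\"unneth theorem shows that the map is a homology
isomorphism at each finite based set. It is therefore a homology
isomorphism on first deloopings, and these are connected infinite loop
spaces. In (2), the $j$-th space of the spectrum is the infinite
symmetric product of $Y_+\wedge S^j$, and the Dold--Thom theorem
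\cite{DoldThom} applies. For (3), following Dold \cite{Dold}, note that
$\bZ[Y]\to\bZ[Y']$ is a homotopy equivalence of simplicial abelian groups
and that $\bZ[\SP^mY]$ is the degreewise $m$-th symmetric power of
$\bZ[Y]$.
\end{proof}

The next lemma is how we kill homology classes in both of the
constructions that follow.

\begin{lem}\label{lemkill}
Let $n\geq1$, let $Z$ be an $(n-1)$-acyclic based space, and let $B$ be a
connected based space. Suppose that $w\colon B\to Z$ and
$\mu\colon Z\times B\to Z'$ are maps such that
\[
b\mapsto\mu(w(b),b)\qquad\text{and}\qquad b\mapsto\mu(*,b)
\]
are homotopic. Then $\mu(-,*)\colon Z\to Z'$ sends $w_*H_n(B)$ to zero.
\end{lem}

\begin{proof}
By the K\"unneth theorem, the projections give an isomorphism
$H_n(Z\times B)\cong H_n(Z)\oplus H_n(B)$, with inverse given by the
inclusions $i_Z$ and $i_B$ of the axes. For $y\in H_n(B)$, we therefore
have $(w,\id)_*y=i_{Z*}w_*y+i_{B*}y$. Apply $\mu_*$ and use the
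hypothesis $\mu_*(w,\id)_*y=\mu_*i_{B*}y$.
\end{proof}

\section{Construction of the ordered group}
\label{secgroup}

In this section we prove Theorem~\ref{mainKT}. We obtain the group by
iterating the following HNN extension.

\begin{cons}
For a homomorphism $\rho\colon H\to G$, let
\[
P(\rho)=\langle\,G\times H,\ t\mid t(1,h)t^{-1}=(\rho(h),h)
\text{ for }h\in H\,\rangle.
\]
\end{cons}

\begin{thm}\label{thmHNN}
If $G$ and $H$ are orderable, then so is $P(\rho)$.
\end{thm}

The proof depends on a criterion for ordering an extension of a free
group.

\begin{lem}\label{lemorder}
Let $R$ be a free normal subgroup of a group $P$, with $P/R$ orderable.
Suppose that $R^{\mathrm{ab}}$ embeds $P$-equivariantly in $\bZ[I]$,
where $I$ is a $P$-set with an invariant total order. Then $P$ is
orderable.
\end{lem}

\begin{proof}
By the theorems of Magnus and Witt \cite[Ch.~5]{MKS}, the lower central
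series $\gamma_nR$ has trivial intersection, and
$\gamma_nR/\gamma_{n+1}R$ embeds naturally in
$(R^{\mathrm{ab}})^{\otimes n}$. Hence it embeds $P$-equivariantly in
$\bZ[I^n]$. Order $I^n$ lexicographically, and call a nonzero element of
$\bZ[I^n]$ positive if its coefficient at the least index in its support
is positive. This gives a $P$-invariant order on each
$\gamma_nR/\gamma_{n+1}R$.

Now call $p\in P$ positive if its image in $P/R$ is positive, or if it
lies in $\gamma_nR\setminus\gamma_{n+1}R$ for some $n$ and has positive
class. The positive elements are closed under products and conjugation,
and for $p\neq1$ exactly one of $p$ and $p^{-1}$ is positive.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmHNN}]
Choose orders on $G$ and $H$. Let $W$ be the group of sequences
$(g_i)_{i\in\bZ}$ in $G$ with $g_i=1$ for all sufficiently negative $i$,
ordered by the first nontrivial coordinate. Let $N=W\times H$ and
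$Q=N\rtimes\langle t\rangle$, where $t$ centralizes $H$ and
$(tgt^{-1})_i=g_{i+1}$ for $g\in W$. The shift preserves the order on
$W$, so $Q$ is ordered lexicographically by the exponent of $t$, then by
$H$, and then by $W$.

Let $\tilde\rho(h)\in W$ have coordinate $\rho(h)$ for $i\geq1$ and
coordinate $1$ for $i\leq0$. Identify $G$ with the zeroth coordinate of
$W$. The formulas
\[
\pi(g,h)=(g\tilde\rho(h),h),\qquad\pi(t)=t
\]
respect the relations of $P=P(\rho)$, and so define a homomorphism
$\pi\colon P\to Q$. It is injective on $G\times H$.

Let $H_0=\pi(1\times H)$. We claim that $Q/H_0$ has a $Q$-invariant total
order. The map $(g,h)H_0\mapsto g\tilde\rho(h)^{-1}$ identifies $N/H_0$
with $W$, where $(g,h)\in N$ acts by $x\mapsto gx\tilde\rho(h)^{-1}$.
This action preserves the order on $W$. Order the cosets $t^jnH_0$, for
$n\in N$, first by $j$ and then by $nH_0$. The element $t$ preserves this
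order, and so does $N$ because it is normal in $Q$. This proves the
claim.

The kernel $R$ of $\pi$ meets the conjugates of $G\times H$ trivially.
It therefore acts freely on the Bass--Serre tree $T$ of the HNN extension
\cite{Serre}. It follows that $R$ is free and that $R^{\mathrm{ab}}$ is
isomorphic to $H_1(R\backslash T)$ as a $P$-module. This is a submodule
of the cellular $1$-chains of $R\backslash T$. The group $P$ preserves
the standard orientation of the edges of $T$, so these chains form the
permutation module on
\[
R\backslash P/(1\times H)=\pi(P)/H_0\subset Q/H_0.
\]
Since $P/R$ is a subgroup of $Q$, Lemma~\ref{lemorder} applies.
\end{proof}

Next we keep track of maps to a connected based space $Y$.

\begin{defn}
A \emph{model over $Y$} consists of an orderable group $G$, a based CW
complex $B_G$ of type $K(G,1)$, and a based map $f\colon B_G\to Y$ that is
surjective on $\pi_1$. Its \emph{fiber} $\Phi_G$ is the connected space
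of pairs $(a,\gamma)$, where $a\in B_G$ and $\gamma$ is a path from
$f(a)$ to the basepoint. An \emph{enlargement} of the model is a model
$B_{G'}\to Y$ that extends $f$ along an inclusion of complexes
$B_G\subset B_{G'}$ injective on $\pi_1$.
\end{defn}

Models exist, since we can take $G$ to be free. The union of a sequence
of enlargements is a model, and the homology of its fiber is the colimit
of the homologies of the fibers.

\begin{lem}\label{lemenlarge}
Let $n\geq1$, and suppose that $\Phi_G$ is $(n-1)$-acyclic. For any
orderable group $H$ and map $w\colon BH\to\Phi_G$, there is an
enlargement $P$ such that $w_*H_n(H)$ maps to zero in $H_n(\Phi_P)$.
\end{lem}

\begin{proof}
Write $w(b)=(w_1(b),\gamma_b)$. After a homotopy, we can assume that $w$
is based and $w_1$ is cellular. Let $\rho\colon H\to G$ be the
homomorphism induced by $w_1$. Form $B_P$ by attaching $BH\times[0,1]$ to
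$B_G\times BH$, identifying $(b,0)$ with $(w_1(b),b)$ and $(b,1)$ with
$(*,b)$. Both attaching maps are injective on $\pi_1$, so $B_P$ is
aspherical with fundamental group $P=P(\rho)$. This group is orderable by
Theorem~\ref{thmHNN}.

Map $B_G\times BH$ to $Y$ by $(a,b)\mapsto f(a)$, and map the cylinder by
$(b,s)\mapsto\gamma_b(s)$. This makes $P$ an enlargement of $G$. Define
\[
\mu\colon\Phi_G\times BH\to\Phi_P,\qquad
\mu((a,\gamma),b)=((a,b),\gamma).
\]
The points $((b,s),\gamma_b|_{[s,1]})$, with the paths reparametrized,
give a homotopy from $\mu(w(b),b)$ to $\mu(*,b)$. Now apply
Lemma~\ref{lemkill}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainKT}]
We show by induction on $n$ that every model over every connected space
has an enlargement with $n$-acyclic fiber. For $n=0$ there is nothing to
prove. Let $n\geq1$ and assume the statement for $n-1$.

First, every connected space $Z$ receives a map $BH\to Z$ that is
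surjective on $H_n$, with $H$ orderable. Indeed, by induction there is a
model over $Z$ with $(n-1)$-acyclic fiber, and the Serre spectral
sequence gives the surjectivity.

Now take a model over $Y$, and enlarge it to a model $G_0$ with
$(n-1)$-acyclic fiber. Apply the previous paragraph to $Z=\Phi_{G_0}$,
then Lemma~\ref{lemenlarge}, and then the inductive hypothesis. We obtain
an enlargement $G_1$ with $(n-1)$-acyclic fiber such that
$H_n(\Phi_{G_0})\to H_n(\Phi_{G_1})$ is zero. Repeating this gives a
sequence of enlargements whose union has $n$-acyclic fiber. This
completes the induction.

Finally, choose a sequence of enlargements whose $n$-th term has
$n$-acyclic fiber. Its union has acyclic fiber.
\end{proof}

\section{Construction of the coefficient algebra}
\label{seccoef}

Throughout this section, $G$ is a fixed ordered group. We construct a
division algebra $U$ for which the following rings have acyclic unit
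groups.

\begin{defn}
A \emph{pattern} is a square matrix $c=(c_{ij})$ of elements of $G$, of
any size $m\geq1$, such that
\[
c_{ij}\geq1,\qquad c_{ii}=1,\qquad c_{il}\leq c_{ij}c_{jl}.
\]
For a division algebra $U$, let $\Lambda_c(U)$ be the ring
\[
\Lambda_c(U)=\{a\in M_m(\ser UG)\mid v(a_{ij})\geq c_{ij}
\text{ for all }i,j\}.
\]
\end{defn}

We also view elements of $\Lambda_c(U)$ as series $\sum a_gg$ with
$a_g\in M_m(U)$, and we regard $U$ as the subring of scalar matrices.

\begin{thm}\label{thmcoef}
Every division algebra has an extension $U$ such that the group
$\Lambda_c(U)^\times$ is acyclic for every pattern $c$.
\end{thm}

We prove this at the end of the section. The first step is the conjugacy
principle mentioned in the introduction, which we derive from
Theorem~\ref{thmCohn}.

\begin{lem}\label{lemconj}
Let $F$ and $U$ be division algebras. Any two homomorphisms
$\phi,\psi\colon F\to M_m(U)$ are conjugate by an element of $\GL_m(U')$
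for some extension $U'$ of $U$.
\end{lem}

\begin{proof}
Regard the row vectors $U^{1\times m}$ as a $(U,F)$-bimodule through
$\phi$, and the column vectors $U^{m\times1}$ as an $(F,U)$-bimodule
through $\psi$. Let $M=U^{1\times m}\otimes_FU^{m\times1}$, and let $T$
be its tensor ring over $U$. Let $t\in M_m(T)$ have entries
$t_{ij}=e_i\otimes e_j$. For a row $a$ and a column $b$ over $U$, we have
$atb=a\otimes b$. It follows that $\phi(f)t=t\psi(f)$ for all $f\in F$.

By Theorem~\ref{thmCohn}, it remains to show that $t$ is full. Suppose
that $t=AB$, with $A$ of size $m\times r$ and $r<m$. Taking homogeneous
parts of degree one gives $t=A_0B_1+A_1B_0$, where $A_0$ and $B_0$ are
matrices over $U$. Since $r<m$, there are a nonzero row $a$ with $aA_0=0$
and a nonzero column $b$ with $B_0b=0$. Then $a\otimes b=atb=0$. This is
impossible for nonzero vectors in a tensor product over the division ring
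$F$.
\end{proof}

\begin{lem}\label{lemder}
Let $F\subset U$ be division algebras and $\delta\colon F\to U$ a
$k$-linear derivation. There is an element $u$ of an extension of $U$
such that $\delta(f)=uf-fu$ for all $f\in F$.
\end{lem}

\begin{proof}
By Lemma~\ref{lemconj}, there is an invertible matrix $t$ over an
extension of $U$ with
\[
\begin{pmatrix}f&\delta(f)\\0&f\end{pmatrix}t
=t\begin{pmatrix}f&0\\0&f\end{pmatrix}
\qquad(f\in F).
\]
Choose $j$ with $t_{2j}\neq0$. Then $t_{2j}$ commutes with $F$, and
$ft_{1j}+\delta(f)t_{2j}=t_{1j}f$. Take $u=t_{1j}t_{2j}^{-1}$.
\end{proof}

Successive approximation now extends Lemma~\ref{lemconj} to the rings
$\Lambda_c$.

\begin{lem}\label{lemrigid}
Let $F\subset U$ be division algebras, and let $S\subset G_{\geq1}$ be a
well-ordered submonoid. Let $\phi\colon F\to\Lambda_c(U)$ be a
homomorphism such that every $\phi(f)$ has support in $S$. Then there are
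an extension $U'$ of $U$ and a unit $t\in\Lambda_c(U')^\times$ with
$t\phi(f)t^{-1}=f$ for all $f\in F$.
\end{lem}

\begin{proof}
The relation $c_{ij}=1$ is a preorder on $\{1,\dotsc,m\}$. Choose a
function $\beta$ from this set to itself such that $c_{ij}=1$ implies
$\beta(i)\leq\beta(j)$, and such that $\beta(i)=\beta(j)$ if and only if
$c_{ij}=c_{ji}=1$.

Give the group $G\times\bZ$ the lexicographic order, with $G$ compared
first, and write $\mathbf1=(1,0)$ for its identity. Say that a position
$(i,j)$ is \emph{allowed} for $s=(g,d)$ if $g\geq c_{ij}$ and
$\beta(j)-\beta(i)=d$. For $a\in\Lambda_c(U)$, let $a_s$ be the matrix
obtained from $a_g$ by keeping only the positions allowed for $s$. Then
\[
(aa')_s=\sum_{s's''=s}a_{s'}a'_{s''},
\]
and $a_s=0$ unless $s\geq\mathbf1$. If $a$ has support in $S$, then its
nonzero components have indices in the well-ordered set
$\tilde S=S\times\{-m,\dotsc,m\}$.

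The map $a\mapsto a_{\mathbf1}$ is a homomorphism onto the ring of block
diagonal matrices whose blocks are the fibers of $\beta$, and this ring
is contained in $\Lambda_c(U)$. Apply Lemma~\ref{lemconj} to each block.
After extending $U$ and conjugating $\phi$ by a block diagonal matrix, we
can assume that $\phi(f)_{\mathbf1}=f$. The supports still lie in $S$.

We construct $t$ with $t_{\mathbf1}=1$ and $t\phi(f)=ft$ by transfinite
recursion over the indices $s>\mathbf1$ in $\tilde S$. We extend the
coefficient algebra at each step and take unions at limits. Suppose the
components $t_{s'}$ have been chosen for $s'<s$. Let $t'$ be the element
of $\Lambda_c$ with these components and no others, and put
\[
\epsilon(f)=t'\phi(f)-ft'.
\]
The inductive hypothesis is that $\epsilon(f)_{s'}=0$ for $s'<s$. It
persists at limits, because the component of index $s'$ depends only on
the components of $t'$ of index at most $s'$.

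From the identity $\epsilon(ff')=\epsilon(f)\phi(f')+f\epsilon(f')$, we
get
\[
\epsilon(ff')_s=\epsilon(f)_sf'+f\epsilon(f')_s.
\]
Each entry of $\epsilon(-)_s$ is therefore a $k$-linear derivation, and
the entries at positions not allowed for $s$ are zero. By
Lemma~\ref{lemder}, over an extension there is a matrix $t_s$, zero at
the positions not allowed for $s$, with $t_sf-ft_s=-\epsilon(f)_s$.
Adding this component to $t'$ cancels $\epsilon(f)_s$ and leaves the
lower components unchanged.

The recursion produces an extension $U'$ and $t\in\Lambda_c(U')$ with
$t\phi(f)=ft$. All nonzero components of $1-t$ have index greater than
$\mathbf1$. By Theorem~\ref{thmMN}(2) for $G\times\bZ$, the series
$\sum_n(1-t)^n$ has only finitely many contributions to each component.
It defines an element of $\Lambda_c(U')$ inverse to $t$.
\end{proof}

We can now prove the absorption principle. For an ordered group $H$, the
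scalar matrices $h\in H$ in $\Lambda_c(\ser UH)$ commute with the subring
$\Lambda_c(U)$.

\begin{prop}\label{propabsorb}
Let $H$ be a finitely generated ordered group and
$\rho\colon H\to\Lambda_c(U)^\times$ a homomorphism. There is an
extension $U'$ of $\ser UH$ such that the homomorphisms
\[
h\mapsto\rho(h)h\qquad\text{and}\qquad h\mapsto h
\]
from $H$ to $\Lambda_c(U')^\times$ are conjugate.
\end{prop}

\begin{proof}
Let $S\subset G_{\geq1}$ be the monoid generated by the supports of
$\rho(h)$, as $h$ ranges over finitely many generators of $H$ and their
inverses. It is well ordered by Theorem~\ref{thmMN}(2), and it contains
the support of $\rho(h)$ for every $h\in H$. Let
$F=\ser kH\subset\ser UH$, and define
$\phi\colon F\to\Lambda_c(\ser UH)$ by
\[
\phi\Bigl(\sum_h\alpha_hh\Bigr)
=\sum_{g\in S}\Bigl(\sum_h\alpha_h\,\rho(h)_g\,h\Bigr)g.
\]
This map is $k$-linear and unital. Since $k$ is central, the coefficient
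of $hg$ in $\phi(\alpha)\phi(\alpha')$ is the finite sum
\[
\sum_{h_1h_2=h}\alpha_{h_1}\alpha'_{h_2}
\sum_{g_1g_2=g}\rho(h_1)_{g_1}\rho(h_2)_{g_2}
=(\alpha\alpha')_h\,\rho(h)_g.
\]
Thus $\phi$ is a homomorphism. It satisfies $\phi(h)=\rho(h)h$ for
$h\in H$, and Lemma~\ref{lemrigid} conjugates it to the inclusion of $F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmcoef}]
Call $U$ \emph{$n$-good} if $\Lambda_c(U)^\times$ is $n$-acyclic for every
pattern $c$. Fix an uncountable regular cardinal $\kappa>|G|$. If $U$ is
the union of an increasing chain $(U_\alpha)_{\alpha<\kappa}$, then the
coefficients of any series in $\ser UG$ lie in a single $U_\alpha$.
Consequently,
\begin{equation}\label{eqcolim}
H_*(\Lambda_c(U)^\times)
=\operatorname*{colim}_{\alpha<\kappa}H_*(\Lambda_c(U_\alpha)^\times).
\end{equation}
We show by induction that every division algebra has an $n$-good
extension. Every division algebra is $0$-good, so let $n\geq1$.

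Suppose that $U$ is $(n-1)$-good. Let $z\in H_n(\Lambda_c(U)^\times)$, and
let $V$ be any extension of $U$. Theorem~\ref{mainKT}, applied to
$B\Lambda_c(U)^\times$, gives an ordered group $H$, a homomorphism
$\rho\colon H\to\Lambda_c(U)^\times$, and a class $y\in H_n(H)$ with
$\rho_*y=z$. Passing to a subgroup, we can take $H$ to be finitely
generated. Apply Proposition~\ref{propabsorb} over $V$ to get an
extension $V'$ of $\ser VH$. The homomorphism
\[
\mu\colon\Lambda_c(U)^\times\times H\to\Lambda_c(V')^\times,
\qquad\mu(a,h)=ah,
\]
then has $\mu\circ(\rho,\id)$ conjugate to $\mu\circ(1,\id)$. By
Lemma~\ref{lemkill}, $z$ maps to zero in $H_n(\Lambda_c(V')^\times)$.

Well order the pairs $(c,z)$ and treat them in succession, taking unions
at limits. We obtain a single extension of $U$ in which all these classes
vanish. By induction, we can extend it further to be $(n-1)$-good.

Starting from any division algebra, we can therefore build a chain
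$(U_\alpha)_{\alpha<\kappa}$ with the following properties. Each
$U_{\alpha+1}$ is $(n-1)$-good, and whenever $U_\alpha$ is $(n-1)$-good,
the maps
\[
H_n(\Lambda_c(U_\alpha)^\times)\to H_n(\Lambda_c(U_{\alpha+1})^\times)
\]
are zero for all $c$. By \eqref{eqcolim}, the union of the chain is
$n$-good. This completes the induction.

To finish, build a chain of length $\kappa$ in which $U_{\alpha+1}$ is
$n$-good whenever $\alpha$ is a limit ordinal plus $n$. For each $n$, the
$n$-good terms are cofinal, so \eqref{eqcolim} shows that the union has
the required property.
\end{proof}

\section{Proof of Theorems~\ref{main} and~\ref{mainuncomp}}
\label{secpf}

In this section we compute the $K$-theory of $D=\ser UG$ when $U$ is as
in Theorem~\ref{thmcoef}, and we deduce the remaining results of the
introduction. The computation uses the following simplicial set, whose
definition makes sense for any $U$.

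\begin{defn}
For a basis $e=(e_1,\dotsc,e_m)$ of the right vector space $D^m$, the
\emph{apartment} $A(e)$ is the set of right $\aO$-submodules
\[
e_1x_1\aO\oplus\dotsb\oplus e_mx_m\aO,\qquad x_1,\dotsc,x_m\in G.
\]
A \emph{lattice} is a member of some apartment. Let $E_m$ be the
simplicial set whose $n$-simplices are the tuples $(L_0,\dotsc,L_n)$ of
lattices lying in a common apartment. Faces omit entries, and
degeneracies repeat them.
\end{defn}

We postpone the proof of the next theorem to Section~\ref{seccontr}.

\begin{thm}\label{thmcontr}
$E_m$ is weakly contractible.
\end{thm}

The group $\GL_m(D)$ acts on $E_m$. To describe the orbits, we use the
homogeneous model of $BG$, whose set of $n$-simplices is
$B_nG=G\backslash G^{n+1}$. Given an $n$-simplex of $E_m$, choose a basis
$e$ with
\begin{equation}\label{eqsplit}
L_r=\bigoplus_ie_ix_i^r\aO\qquad(0\leq r\leq n).
\end{equation}
The \emph{type} of the simplex is the unordered $m$-tuple of the classes
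of $(x_i^0,\dotsc,x_i^n)$ in $B_nG$, for $i=1,\dotsc,m$.

\begin{lem}\label{lemorbit}
The type is independent of the choice of $e$ and induces an isomorphism
\[
\GL_m(D)\backslash E_m\cong\SP^mBG.
\]
For $m\geq1$, the stabilizer of each simplex is isomorphic to
$\Lambda_c(U)^\times$ for some pattern $c$.
\end{lem}

\begin{proof}
Consider the additive category of finite-dimensional right $D$-vector
spaces equipped with $n+1$ right $\aO$-submodules, where maps preserve
each submodule. Formula \eqref{eqsplit} decomposes an object of this
category as a sum of objects $(D;x^0\aO,\dotsc,x^n\aO)$. Each summand has
the local ring $\aO$ as its endomorphism ring. Left multiplication by
$a\in D^\times$ replaces every $x^r$ by $v(a)x^r$, so two such summands
are isomorphic exactly when they have the same class in $B_nG$. By the
Krull--Schmidt theorem, the type is well defined and is a complete
isomorphism invariant. Every type occurs, and types are compatible with
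faces and degeneracies. This proves the first statement.

For the second, rescale the $e_i$ so that $x_i^0=1$. A matrix $a$,
written in the basis $e$, carries $L_r$ into itself if and only if
$v(a_{ij})\geq x_i^r(x_j^r)^{-1}$ for all $i$ and $j$. The elements
\[
c_{ij}=\max_{0\leq r\leq n}x_i^r(x_j^r)^{-1}
\]
form a pattern. The matrices carrying every $L_r$ into itself form the
ring $\Lambda_c(U)$, and the stabilizer is its group of units.
\end{proof}

\begin{cons}
Let $\aL_n$ be the groupoid whose objects are the pairs $(m,\sigma)$,
with $m\geq0$ and $\sigma$ an $n$-simplex of $E_m$. The morphisms
$(m,\sigma)\to(m,\sigma')$ are the elements of $\GL_m(D)$ carrying
$\sigma$ to $\sigma'$. Direct sum of lattices and block sum of matrices
make $\aL_\bullet$ a simplicial permutative category. Forgetting the
lattices and taking types define strict maps
\begin{equation}\label{eqzigzag}
\aV_D\longleftarrow\aL_\bullet\longrightarrow\bN[BG]
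\end{equation}
of simplicial permutative categories, where $\aV_D$ is constant.
\end{cons}

\begin{thm}\label{thmseries}
Let $G$ be an ordered group, let $U$ satisfy the conclusion of
Theorem~\ref{thmcoef}, and let $D=\ser UG$. On diagonal nerves, the left
map in \eqref{eqzigzag} is a weak equivalence and the right map is a
homology isomorphism. Consequently, $K(D)\simeq H\bZ\wedge BG_+$.
\end{thm}

\begin{proof}
The part of the diagonal nerve of $\aL_\bullet$ indexed by $m$ is the
Borel construction for the action of $\GL_m(D)$ on $E_m$. It is
equivalent to $B\GL_m(D)$ by Theorem~\ref{thmcontr}.

By Lemma~\ref{lemorbit}, the components of the nerve of $\aL_n$
correspond bijectively to the elements of $\bN[B_nG]$. Each component is
a point (for $m=0$) or the classifying space of a group
$\Lambda_c(U)^\times$, and so is acyclic. The right map is thus a
homology isomorphism in each simplicial degree, and hence on diagonals.
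The last statement follows from Proposition~\ref{propK}(1) and~(2).
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{mainuncomp}]
Replace $Y$ by its singular complex. By Theorem~\ref{mainKT}, there are
an ordered group $G$ and a map $BG\to Y$ with acyclic homotopy fiber.
Choose an extension $U$ of $U_0$ by Theorem~\ref{thmcoef}, and put
$D=\ser UG$. Compose the right map of \eqref{eqzigzag} with
$\bN[BG]\to\bN[Y]$. Theorem~\ref{thmseries} and Proposition~\ref{propK}
give the homology isomorphism of $E_\infty$ spaces and the equivalence
$K(D)\simeq H\bZ\wedge Y_+$.

For $m=1$, the lattices are the submodules $g\aO$, and $E_1=EG$ with
$D^\times$ acting through $v$. The resulting map $BD^\times\to BG$ is
therefore $Bv$. Its homotopy fiber is $B\aO^\times$, which is acyclic
because $\aO=\Lambda_c(U)$ for the pattern of size one. The homotopy
fiber of $BD^\times\to Y$ then fibers over an acyclic space with acyclic
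fiber, and so is acyclic.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corgroups}]
Choose a free resolution $0\to F'_n\to F_n\to A_n\to0$ for each $n$.
Attaching $(n+1)$-cells to a wedge of $n$-spheres according to this
resolution gives a connected complex whose reduced homology is $A_n$ in
degree $n$ and zero otherwise. Apply Theorem~\ref{main} to the wedge of
these complexes.

Now suppose that $k$ and the $A_n$ are countable. The resulting $D$ is
the directed union of its countable division subalgebras. Their
$K$-groups are countable, and $K$-theory preserves directed unions. We
can therefore choose countable division subalgebras
$D_0\subset D_1\subset\dotsb$ such that $K_*(D_0)\to K_*(D)$ is
surjective and the kernel of $K_*(D_i)\to K_*(D)$ maps to zero in
$K_*(D_{i+1})$. Their union has the same $K$-groups as $D$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corlocal}]
By Quillen's calculation \cite{Quillen}, $K(\bF_p)_{(p)}\simeq
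H\bZ_{(p)}$. For $D$ of characteristic $p$, the spectrum $K(D)_{(p)}$ is
a module over this ring spectrum, so it is a generalized
Eilenberg--Mac\,Lane spectrum. It is connective and has
$\pi_0=\bZ_{(p)}$. Conversely, given such a spectrum $X$, apply
Theorem~\ref{main} with $k=\bF_p$ to a connected space with
$H_n(Y)\cong\pi_nX$ for $n\geq1$.
\end{proof}

\section{Contractibility of the lattice complex}
\label{seccontr}

This section proves Theorem~\ref{thmcontr}. It uses nothing from
Sections~\ref{secgroup} and~\ref{seccoef}, and $U$ may be any division
algebra. Since $G$ need be neither archimedean nor abelian, we replace
the usual geodesic contraction of a building by a combinatorial argument.

For a set $C$, write $EC$ for the simplicial set of all tuples of
elements of $C$. It is contractible when $C$ is nonempty. We begin by
studying certain subcomplexes of $E(G^\Phi)$, where $\Phi$ is a finite
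set.

\begin{defn}
A subset of $G^\Phi$ is \emph{convex} if it is closed under
coordinatewise minimum and under the right translations
$(x_f)\mapsto(x_fg)$, $g\in G$. A \emph{wall} is a triple $(f,f',\gamma)$
with $f\neq f'$ in $\Phi$ and $\gamma\in G$. Its two \emph{sides} are the
convex sets
\[
\{x\mid x_f\leq\gamma x_{f'}\}\qquad\text{and}\qquad
\{x\mid x_f\geq\gamma x_{f'}\}.
\]
For a finite set $\aW$ of walls and a subset $C\subset G^\Phi$, let
$E_{\aW}C\subset EC$ consist of the tuples that, for each wall in $\aW$,
lie entirely in one of its sides.
\end{defn}

\begin{lem}\label{lemconvex}
If $C$ is nonempty and convex, then $E_{\aW}C$ is weakly contractible.
\end{lem}

\begin{proof}
We use induction on the number of walls. When there are none,
$E_{\aW}C=EC$. Otherwise, let $\aW'$ be obtained from $\aW$ by removing a
wall $(f,f',\gamma)$, and let $C^-$ and $C^+$ be the intersections of $C$
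with its two sides. Then
\[
E_{\aW}C=E_{\aW'}C^-\cup E_{\aW'}C^+,\qquad
E_{\aW'}C^-\cap E_{\aW'}C^+=E_{\aW'}(C^-\cap C^+).
\]
If one of $C^\pm$ is empty, the inductive hypothesis applies to the
other. If both are nonempty, it suffices to show that the convex set
$C^-\cap C^+$ is nonempty.

Choose $x\in C^-$ and $y\in C^+$. After right translation, we can assume
that $x_{f'}=y_{f'}=1$, so that $x_f\leq\gamma\leq y_f$. Put
$g=x_f^{-1}\gamma\geq1$. The point $z=\min(xg,y)$ lies in $C$ and has
$z_f=\gamma$ and $z_{f'}=1$. It therefore lies in both sides.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmcontr}]
The case $m=0$ is trivial. For $m\geq1$, let $\Phi$ be a finite set of
nonzero vectors spanning $D^m$. Let $E_m(\Phi)$ be the union of the
subcomplexes $EA(e)$ over all bases $e\subset\Phi$. Since $E_m$ is the
directed union of the $E_m(\Phi)$, it is enough to show that each of
these is weakly contractible.

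For $x\in G^\Phi$ and a basis $e\subset\Phi$, define
\[
L(x)=\sum_{f\in\Phi}fx_f\aO,\qquad
C_e=\Bigl\{x\in G^\Phi\Bigm|L(x)=\bigoplus_{f\in e}fx_f\aO\Bigr\}.
\]
We have $L(\min(x,y))=L(x)+L(y)$ and $L(xg)=L(x)g$, and the same
identities hold for the sums over $e$. Hence $C_e$ is convex, and $L$
maps it into $A(e)$.

For each linearly dependent subset $\Psi\subset\Phi$, fix a nontrivial
relation $\sum_{f\in\Psi}fa_f=0$. Let $\aW$ consist of the walls
$(f,f',v(a_f)v(a_{f'})^{-1})$, for all these relations and all
$f\neq f'$ with $a_f$ and $a_{f'}$ nonzero. We claim that
\begin{equation}\label{eqcover}
E_{\aW}(G^\Phi)=\bigcup_{e\subset\Phi}E_{\aW}C_e.
\end{equation}

To see this, let $\sigma$ be a simplex of the left side, and let $\Psi$
be a dependent subset. On the elements $f\in\Psi$ with $a_f\neq0$, define
\[
f\preceq f'\quad\text{if}\quad
v(a_f)^{-1}x_f\leq v(a_{f'})^{-1}x_{f'}
\text{ for every entry $x$ of $\sigma$}.
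\]
This relation is transitive, and it is total by the choice of $\aW$. Let
$f_0$ be a greatest element. For every entry $x$ of $\sigma$, we then
have
\[
f_0x_{f_0}=-\sum_{f\in\Psi\setminus\{f_0\}}fa_fa_{f_0}^{-1}x_{f_0}
\ \in\sum_{f\in\Psi\setminus\{f_0\}}fx_f\aO.
\]
Thus deleting $f_0$ from $\Psi$ changes neither the span of $\Psi$ nor
any of the modules $\sum_{f\in\Psi}fx_f\aO$ for $x$ in $\sigma$. Starting
with $\Psi=\Phi$ and repeating, we reach a basis $e$ such that $C_e$
contains every entry of $\sigma$. This proves \eqref{eqcover}.

It follows that $L$ defines a simplicial map
\[
L\colon E_{\aW}(G^\Phi)\to E_m(\Phi)
\]
carrying $E_{\aW}C_e$ into $EA(e)$. For a nonempty set $I$ of bases
contained in $\Phi$, it restricts on intersections to a map
\begin{equation}\label{eqinter}
E_{\aW}\Bigl(\bigcap_{e\in I}C_e\Bigr)\longrightarrow
E\Bigl(\bigcap_{e\in I}A(e)\Bigr).
\end{equation}
Each side of \eqref{eqinter} is empty or weakly contractible, the left
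side by Lemma~\ref{lemconvex}. If the left side is nonempty, then so is
the right.

Conversely, suppose that a lattice $M$ lies in $A(e)$ for every $e\in I$.
For each $f\in\Phi$, taking coordinates in an $\aO$-basis of $M$ shows
that $\{a\in D\mid fa\in M\}=x_f\aO$ for a unique $x_f\in G$. Then
$L(x)\subset M$, and $M=\bigoplus_{f\in e}fx_f\aO$ for every $e\in I$.
Hence $x$ lies in every $C_e$ with $e\in I$, and the left side is
nonempty.

All the maps \eqref{eqinter} are therefore weak equivalences. By the
gluing lemma for these two finite covers, $L$ is a weak equivalence. Its
source is weakly contractible by Lemma~\ref{lemconvex}, and so
$E_m(\Phi)$ is weakly contractible.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADS}
Y.~Antol\'in, W.~Dicks, and Z.~\v{S}uni\'c, \emph{Left relatively convex
subgroups}, Topological methods in group theory, London Math. Soc.
Lecture Note Ser., vol. 451, Cambridge Univ. Press, 2018.

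\bibitem{AGP}
P.~Ara, K.~R. Goodearl, and E.~Pardo, \emph{$K_0$ of purely infinite
simple regular rings}, $K$-Theory \textbf{26} (2002), 69--100.

\bibitem{BDH}
G.~Baumslag, E.~Dyer, and A.~Heller, \emph{The topology of discrete
groups}, J. Pure Appl. Algebra \textbf{16} (1980), 1--47.

\bibitem{Bergman}
G.~M. Bergman, \emph{Ordering coproducts of groups and semigroups},
J. Algebra \textbf{133} (1990), 313--339.

\bibitem{CohnSkew}
P.~M. Cohn, \emph{Skew fields: Theory of general division rings},
Encyclopedia Math. Appl., vol. 57, Cambridge Univ. Press, 1995.

\bibitem{CohnFIR}
P.~M. Cohn, \emph{Free ideal rings and localization in general rings},
New Math. Monogr., vol. 3, Cambridge Univ. Press, 2006.

\bibitem{Dold}
A.~Dold, \emph{Homology of symmetric products and other functors of
complexes}, Ann. of Math. (2) \textbf{68} (1958), 54--80.

\bibitem{DoldThom}
A.~Dold and R.~Thom, \emph{Quasifaserungen und unendliche symmetrische
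Produkte}, Ann. of Math. (2) \textbf{67} (1958), 239--281.

\bibitem{Fell}
J.~M.~G. Fell, \emph{Weak containment and induced representations of
groups}, Canad. J. Math. \textbf{14} (1962), 237--268.

\bibitem{GoldmanIwahori}
O.~Goldman and N.~Iwahori, \emph{The space of $\mathfrak p$-adic norms},
Acta Math. \textbf{109} (1963), 137--177.

\bibitem{JSY}
M.~Joswig, B.~Sturmfels, and J.~Yu, \emph{Affine buildings and tropical
convexity}, Albanian J. Math. \textbf{1} (2007), 187--211.

\bibitem{KanThurston}
D.~M. Kan and W.~P. Thurston, \emph{Every connected space has the
homology of a $K(\pi,1)$}, Topology \textbf{15} (1976), 253--258.

\bibitem{MKS}
W.~Magnus, A.~Karrass, and D.~Solitar, \emph{Combinatorial group theory},
Interscience, 1966.

\bibitem{Mandell}
M.~A. Mandell, \emph{An inverse $K$-theory functor}, Doc. Math.
\textbf{15} (2010), 765--791.

\bibitem{Neumann}
B.~H. Neumann, \emph{On ordered division rings}, Trans. Amer. Math. Soc.
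\textbf{66} (1949), 202--252.

\bibitem{Quillen}
D.~Quillen, \emph{On the cohomology and $K$-theory of the general linear
groups over a finite field}, Ann. of Math. (2) \textbf{96} (1972),
552--586.

\bibitem{RSW}
M.~Ramzi, V.~Sosnilo, and C.~Winges, \emph{Every spectrum is the
$K$-theory of a stable $\infty$-category}, arXiv:2401.06510.

\bibitem{Rognes}
J.~Rognes, \emph{A spectrum level rank filtration in algebraic
$K$-theory}, Topology \textbf{31} (1992), 813--845.

\bibitem{Schofield}
A.~H. Schofield, \emph{Representations of rings over skew fields},
London Math. Soc. Lecture Note Ser., vol. 92, Cambridge Univ. Press,
1985.

\bibitem{Segal}
G.~Segal, \emph{Categories and cohomology theories}, Topology
\textbf{13} (1974), 293--312.

\bibitem{Serre}
J.-P. Serre, \emph{Trees}, Springer, 1980.

\bibitem{Thomason}
R.~W. Thomason, \emph{Symmetric monoidal categories model all connective
spectra}, Theory Appl. Categ. \textbf{1} (1995), 78--118.

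\end{thebibliography}

\end{document}
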